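\documentclass[superbib,eqsecnum,prb,nobibnotes]{revtex4}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}
\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\img}{img}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\afk}{\mathfrak{A}}
\newcommand{\hfk}{\mathfrak{h}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\wcal}{\mathcal{W}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\PhiFH}{\Phi_{\mathrm{FH}}}
\newcommand{\lnorm}[1]{\|#1\|^{(\ell)}}

\begin{document}

\title{Phase space properties and the field content of the $\vp^4_3$ model}
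\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\vp^4$ theory in three space-time dimensions satisfies Bostelmann's microscopic phase space condition, at every coupling and throughout its massive symmetric phase. This determines all pointlike fields of the interacting theory: they match the Wick monomials of the free field in number, spin and short distance dimension. An appendix shows that the condition fails for the massless free field in the same space-time dimension.
\end{abstract}

\maketitle

\section{Introduction}

A basic expectation of renormalization theory is that an interacting model has the same local fields as its short distance limit.\cite{Wil} If that limit is free, every Wick monomial should have an interacting counterpart, and there should be nothing else. The first claim can be approached one field at a time. The second concerns all local quantities of the theory at once, including any that might be invisible in perturbation theory.

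Algebraic field theory\cite{Haa} gives the question a precise form. Fredenhagen and Hertel\cite{FH} associated with a net $\ocal\mapsto\afk(\ocal)$ the space $\PhiFH$ of all its pointlike fields with polynomial energy bounds. Haag and Ojima\cite{HO} suggested that finitely many of these fields describe the observables in a small region to any given accuracy. Bostelmann\cite{Bos} turned this idea into the \emph{microscopic phase space condition}, which asks for an asymptotic expansion
\begin{equation}\label{expansion}
 A\sim\sum_i\sigma_i(A)\,\phi_i ,
\end{equation}
uniformly in the bounded operators $A$ of a shrinking double cone. He showed that the $\phi_i$ then span $\PhiFH$, and that they have operator product expansions and normal products.\cite{BosOPE} A stronger version of the condition connects them with the renormalization group.\cite{BDM}

The condition was verified for free fields in Ref.~\onlinecite{Bos}, with the expectation that it holds in interacting models as well. To our knowledge no interacting example has been found. Complete lists of local fields, such as Epstein's,\cite{Eps} likewise concern free theories. Constructive methods do yield individual composite fields, for example the cubic term in the field equation of $\vp^4_3$,\cite{FR} or composite observables of the sine-Gordon model,\cite{GP} but they have not shown that a list of such fields is exhaustive.

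In this paper we treat the $\vp^4_3$ model, for every coupling and every mass above the critical one. The results are as follows.

\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item The net of local algebras satisfies the microscopic phase space condition. Hence products of arbitrary fields have expansions to all orders in Minkowski space.
\item The fields of short distance dimension less than $\gamma$, where $2\gamma$ is not an integer, form the same Lorentz module as the free Wick monomials of dimension less than $\gamma$. Every Wightman field affiliated with the net lies in one of these modules; energy bounds need not be assumed.
\end{enumerate}

The proof uses radial quantization,\cite{FHJ} although the model has no dilation symmetry. We show that every bounded observable in a double cone is equivalent to a square integrable function of the Euclidean field on a surrounding cube. Enlarging the cube acts on these functions by a compact operator, which at small scales is close in norm to that of the free field. Its leading spectral subspaces produce the terms in \eqref{expansion}.

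The estimates come from revealing the field on a surface gradually, through a noisy observation. This is a form of stochastic localization.\cite{Eld} Its combination with the correlation inequality of Ding, Song and Sun\cite{DSS} is taken from Bauerschmidt and Dagallier,\cite{BD} who use a spatially homogeneous version to prove a log-Sobolev inequality. Aizenman and Warzel\cite{AW} applied the same correlation inequality to entanglement in lattice systems. Along the way we obtain a Markov property; on cylinders, such a property was proved by Barashkov and Gunaratnam with other methods.\cite{BG}

Section~\ref{modelsec} defines the model and states the theorem. Sections~\ref{covsec} and~\ref{condsec} contain the Euclidean estimates. In Sec.~\ref{obssec} we pass from bounded operators to random variables, and in Sec.~\ref{fieldsec} we determine the fields. Section~\ref{outlooksec} lists open points. The Appendix settles the case of the massless free field in $2+1$ dimensions, which Ref.~\onlinecite{Bos} left undecided.

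\section{The model and the main result}\label{modelsec}

We first recall the phase space condition. Let $\afk$ be a local, covariant net of von Neumann algebras on its vacuum Hilbert space $\hcal$, with vacuum $\Omega$ and Hamiltonian $H$. We write $\afk(r)$ for the algebra of the double cone of radius $r$ about the origin. For a sesquilinear form $\phi$ we set $\lnorm{\phi}=\|R^\ell\phi R^\ell\|$, where $R=(1+H)^{-1}$.

For $\gamma\geq0$, let $N_\gamma$ be the least $N$ for which there are an $\ell>0$, normal functionals $\sigma_1,\dots,\sigma_N$, and forms $\phi_1,\dots,\phi_N$ with $\lnorm{\phi_i}<\infty$, such that
\begin{equation}\label{mpsc}
 \sup_{A\in\afk(r),\,\|A\|\leq1}\Big\|A-\sum_{i=1}^N\sigma_i(A)\phi_i\Big\|^{(\ell)}=o(r^\gamma)\qquad(r\to0).
\end{equation}
The microscopic phase space condition says that all $N_\gamma$ are finite. If it holds, then by Theorems~3.3 and~3.6 and Proposition~4.2 of Ref.~\onlinecite{Bos} the $\phi_i$ in any expansion of minimal length span the same space $\Phi_\gamma$, this space is Lorentz invariant, and $\PhiFH=\bigcup_\gamma\Phi_\gamma$.

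The model is defined on the lattice torus $(\eps\mathbb{Z}/\Lambda\mathbb{Z})^3$, where $\eps$ and $\Lambda$ are powers of $2$. With $\int=\eps^3\sum_x$ and $C_M=(-\Delta+M)^{-1}$, its measure has a density proportional to
\begin{equation}
 \exp\Big(-\int\Big[\tfrac12\vp(-\Delta\vp)+\tfrac\lambda4\vp^4+\tfrac12\big(m^2+c_\eps(1)\big)\vp^2\Big]\Big),
 \qquad c_\eps(M)=-3\lambda C_M(0)+6\lambda^2\!\int C_M^3 .
\end{equation}
Here $\lambda>0$ and $m^2\in\mathbb{R}$. Let $m_c^2(\lambda)$ be the infimum of those $m^2$ for which the susceptibility $\int\langle\vp(0)\vp(x)\rangle\,dx$ is bounded uniformly in $\Lambda$ and in small $\eps$.

For $m^2>m_c^2(\lambda)$, Peroni and Weber\cite{PW} proved that the lattice measures converge to a Euclidean invariant, reflection positive measure $\mu$ with a mass gap. At weak coupling the construction goes back to Ref.~\onlinecite{FO}; see also Ref.~\onlinecite{DHYZ}. We fix a sequence $\mu_n\to\mu$ of lattice measures. We use only that their susceptibilities are bounded, so bounded differences between conventions for the counterterm are immaterial. The measure $\mu$ yields a Wightman field $\phi$ whose Weyl operators generate a local net.\cite{GJ,DF} We call a net \emph{associated} with the model if $e^{i\phi(f)}\in\afk(\ocal)$ for all real $f$ with $\supp f\subset\ocal$.

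Let $\wcal_\gamma$ be the span of the Wick monomials of dimension at most $\gamma$ in the massless free field and its derivatives. By the wave equation there are $2l+1$ independent derivatives of order $l$, each of dimension $l+\frac12$. Thus $\dim\wcal_\gamma=\sum_{k\leq2\gamma}d_k$, where
\begin{equation}\label{count}
 \sum_{k\geq0}d_kz^k=\prod_{l\geq0}(1-z^{2l+1})^{-(2l+1)}=1+z+z^2+4z^3+4z^4+9z^5+15z^6+\cdots .
\end{equation}

\begin{thm}\label{mainthm}
Let $\lambda>0$ and $m^2>m_c^2(\lambda)$. Every net associated with the $\vp^4_3$ model satisfies the microscopic phase space condition. If $\gamma>0$ and $2\gamma\notin\mathbb{N}$, then $\Phi_\gamma$ and $\wcal_\gamma$ carry equivalent representations of the Lorentz group. In particular $N_\gamma=\sum_{k<2\gamma}d_k$.
\end{thm}

Below, $c$, $C$ and the constants implied by $\lesssim$ are positive and independent of $n$. They may change from line to line, and $n$ is always taken sufficiently large.

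\section{Covariance estimates}\label{covsec}

In this section we study how correlations on the lattice respond to a mass term concentrated on a surface. A \emph{tilt} of mass $V\geq0$ is a probability measure proportional to $\exp\int(h\vp-\frac12V\vp^2)\,\mu_n$, with an arbitrary function $h$. We allow $V(x)=\infty$, meaning that $\vp(x)$ is frozen at a given value. Let $\Gamma(x,y)$ be the covariance of a tilt, and $G_V(x,y)$ the covariance when $h$ and the frozen values vanish.

The FKG, Ding--Song--Sun and Griffiths inequalities give
\begin{equation}\label{dss}
 0\leq\Gamma\leq G_V\leq G_{V'}\qquad(V'\leq V)
\end{equation}
pointwise; see Sec.~2 of Ref.~\onlinecite{BD} for the middle inequality in the case of $\vp^4$ spins. At $h=0$, the truncated four-point function lies between $-6\lambda\int\prod_{i=1}^4G_V(x_i,v)\,dv$ and $0$.\cite{BFS1} For $W\geq0$ and $G=G_{V+sW}$ this says
\begin{equation}\label{skeleton}
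 0\leq(\partial_sG+GWG)(x,y)\leq3\lambda\int G(x,v)G(v,y)\Big(\int W\,G(v,\cdot)^2\Big)dv .
\end{equation}

We begin with a constant mass $V=M$.

\begin{lemm}\label{homlemma}
For $0\leq M\leq\eps^{-2}$,
\begin{equation}\label{decay}
 G_M(x)\lesssim(|x|+\eps)^{-1}e^{-c\sqrt{1+M}\,|x|}.
\end{equation}
Moreover $\|G_0-C_1\|_\infty\lesssim1$, and for $1\leq M\leq\eps^{-2}$,
\begin{equation}\label{close}
 \|G_M-C_M\|_1\lesssim M^{-3/2},\qquad\|G_M-C_M\|_\infty\lesssim1 .
\end{equation}
\end{lemm}

\begin{proof}
For $m^2=1$ and small $\lambda$ one has $\|G_0-C_1\|_1+\|G_0-C_1\|_\infty\leq C\lambda$, uniformly in the cutoffs. This is the two-point estimate of Brydges, Fr\"ohlich and Sokal;\cite{BFS2} for the torus see Sec.~4 of Ref.~\onlinecite{BD}. For large $M$, choose $m_*$ with $m^2+M+c_\eps(1)=m_*^2+c_\eps(m_*^2)$, so that $m_*^2=M+O(\sqrt M)$. In units of $1/m_*$, the function $G_M$ belongs to unit mass and coupling $\lambda/m_*$. This gives \eqref{close} for large $M$.

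Put $\chi_M=\int G_M$. Using the assumed bound on $\chi_0$ for bounded $M$, and the Brascamp--Lieb inequality for $M\geq\eps^{-2}$, we obtain for all $M\geq0$
\begin{equation}\label{chi}
 \chi_M\leq(1+M)^{-1}+C(1+M)^{-3/2},\qquad\|G_M\|_2^2\lesssim(1+M)^{-1/2}.
\end{equation}
The second bound follows from the first and the infrared bound.\cite{FSS} By \eqref{dss} and \eqref{skeleton}, $0\leq-\partial_MG_M\leq G_M*G_M\lesssim1$. This proves the remaining cases of \eqref{close} and the bound on $G_0-C_1$.

To get decay, let $y(M)=\int G_M(x)(\cosh\theta|x_i|-1)\,dx$, with $|x_i|$ the distance on the circle. The inequality $-\partial_MG_M\leq G_M*G_M$ gives $-y'\leq y(2\chi_M+y)$. Hence $z=(1+M)^2y$ satisfies
\[
 -z'\leq C(1+M)^{-3/2}z+(1+M)^{-2}z^2,\qquad z(\infty)=2\eps^{-2}(\cosh\theta\eps-1).
\]
For $\theta=c\sqrt{1+M}$ with $c$ small, it follows that $z(M')\lesssim\theta^2$ for all $M'\geq M$. Let $\theta|x|\geq1$. On $\{|v|\geq|x|/2\}$ the function $G_{M'}$ is then $O(\theta)$, and its integral is $O(\theta^2(1+M')^{-2}e^{-c\theta|x|})$. By Cauchy--Schwarz and \eqref{chi},
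\[
 G_M(x)\leq\int_M^\infty G_{M'}*G_{M'}(x)\,dM'\lesssim\theta^{3/2}e^{-c\theta|x|}\int_M^\infty(1+M')^{-5/4}dM'\lesssim\theta e^{-c\theta|x|}.
\]
For $\theta|x|\leq1$, the bound \eqref{decay} follows from $G_M\leq C_1+C$.
\end{proof}

We note three consequences. First, since $\hat G_0(p)\lesssim(1+p^2)^{-1}$, the field can be smeared with bounded, compactly supported densities $f$ on a coordinate plane. Such variables $\vp(f)$ are $L^2$ limits of smoothly smeared fields, uniformly in $n$. Second, differentiating the logarithm of the Laplace transform twice and using \eqref{dss} gives
\begin{equation}\label{subgauss}
 \E\,e^{\vp(f)}\leq\exp\tfrac12\langle|f|,G_0|f|\rangle .
\end{equation}
Third, under $\mu$ the rescaled field
\begin{equation}\label{scaled}
 \vp^{(r)}(x)=r^{1/2}\vp(rx)
\end{equation}
converges as $r\to0$ to the massless Gaussian field, in law and with all moments, for such test densities. Indeed, its covariance tends to $1/(4\pi|x|)$ by the lemma, and its fourth cumulants are $O(r)$. For $f\geq0$, the Lee--Yang property bounds the higher cumulants of $\vp(f)$ in terms of the fourth.\cite{New}

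The next inequality is a variant of the Simon--Lieb inequality\cite{SL} which holds in any external field.

\begin{lemm}\label{sublemma}
For every tilt of mass $V$ and every $M>0$, one has $\Gamma\leq G_{V+M}+MG_{V+M}\Gamma$ pointwise.
\end{lemm}

\begin{proof}
Let $Y=M\vp+\sqrt M\,\eta$, with independent white noise $\eta$. Given $Y$, the field is distributed as a tilt of mass $V+M$ with external field $h+Y$. Let $m_x(Y)$ be its mean at $x$. Then
\[
 \Gamma(x,y)\leq G_{V+M}(x,y)+\Cov\big(m_x(Y),\vp(y)\big).
\]
By \eqref{dss}, $(G_{V+M}Y)(x)-m_x(Y)$ is increasing in $Y$, so its average over $\eta$ is increasing in $\vp$. The FKG inequality therefore allows us to replace $m_x(Y)$ by $(G_{V+M}Y)(x)$ in the last term.
\end{proof}

A \emph{square} $q$ will be a closed square parallel to two axes, with dyadic corners, whose side $D\leq1$ is a power of $2$. We put $\delta_q=\eps^{-1}1_q$ and $\int_q=\int\delta_q$. For $x\in q$ let $d(x)=\eps+\dist(x,\partial q)$.

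\begin{lemm}\label{steplemma}
There are $\kappa,C>0$ such that for each small $\theta>0$ one can choose $K\geq1$ and $\xi_0\leq1$ with the following property. If $x\in q$, $|z-x|+\eps\leq\theta\xi$, $\xi\leq\xi_0$ and $K\xi\leq D$, then
\[
 \xi^{-2}\int G_{\xi^{-2}+K\xi^{-1}\delta_q}(z,\cdot)\leq C\theta^\kappa .
\]
If also $K\xi\leq d(x)$, the same holds with $1$ in place of $\kappa$.
\end{lemm}

\begin{proof}
Take $\xi$ as the unit of length, so that the coupling is $\lambda\xi$. Let $G^s=G_{1+s\delta_q}$, and let $C^s$ be its free counterpart. By \eqref{decay}, both are bounded in the norm $\sup_x\int|F(x,\cdot)|(1+\delta_q)$. By \eqref{decay} and \eqref{close}, $G^0-C^0$ tends to $0$ in this norm as $\xi\to0$.

We have $\partial_sC^s=-C^s\delta_qC^s$. By \eqref{skeleton}, $G^s$ solves the same equation up to an error of norm $O(\xi)$, because $\int_qG^s(v,\cdot)^2$ has only a logarithmic singularity at $q$. Gronwall's lemma shows that $G^K-C^K$ has norm at most $\theta$ once $\xi_0$ is small, depending on $K$ and $\theta$.

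Now $\int C^K(z,\cdot)=\E_z e^{-K\tau}$. Here $\tau$ is the integral of $\delta_q$ along the random walk with generator $\Delta$, stopped at rate $1$. Suppose $d(x)\geq K$. The walk is stopped before reaching the plane of $q$ with probability at most $\theta$. If it reaches the plane, its local time there is exponentially distributed with mean of order $1$. It travels a distance $K/2$ with probability $O(e^{-cK})$. Hence $\E_ze^{-K\tau}\leq\theta+C/K$.

In general, $q$ contains a quadrant of radius $K/2$ at $x$. For $\theta\leq\rho\leq\theta^{1/2}$, start the unstopped walk within distance $\rho$ of $x$ and run it until distance $4\rho$. Its local time on $q$ has first moment $\gtrsim\rho$ and second moment $\lesssim\rho^2$, so it exceeds $c\rho$ with probability at least $c$. There are $\gtrsim\log(1/\theta)$ successive such trials, and the walk is stopped during them with probability $O(\theta)$. Thus $\E_ze^{-K\tau}\leq C\theta^\kappa+e^{-cK\theta}$. It remains to choose $K$ large.
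\end{proof}

Iteration of this lemma gives the main estimate of the section. For $x\in q$ and $s\geq0$ set
\[
 w_s(x)=\min\big\{(1+sD)^{-\kappa},\,(1+s\,d(x))^{-1}\big\}.
\]
Summing over the distance to $\partial q$, we find
\begin{equation}\label{wint}
 \int_qw_s^{8/5}\lesssim D^2(1+sD)^{-1-\kappa'},\qquad\kappa'=3\kappa/5 .
\end{equation}
Repeated bisection divides $q$ into cells of side $\xi=D,D/2,\dots$, ending with single sites; boundary sites are assigned by a fixed rule. Let $\Pi_\xi$ denote averaging over these cells. Put $g(\rho)=\rho^{-1}e^{-c\rho}$.

\begin{prop}\label{surfprop}
Let $q,q'$ be squares of sides $D,D'$ at distance $\rho\geq40\max\{D,D'\}$. For every tilt of mass $V\geq s\delta_q+t\delta_{q'}$ and all $x\in q$, $y\in q'$,
\begin{align}
 \Gamma(x,y)&\lesssim g(\rho)\,w_s(x)^{4/5}w_t(y)^{4/5},\label{surfA}\\
 \int_q\big|(1-\Pi_\xi)\Gamma(\cdot,y)\big|&\lesssim g(\rho)\,w_t(y)^{4/5}D^2(\xi/D)^{3/4}.\label{surfB}
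\end{align}
\end{prop}

\begin{proof}
We proceed in four steps.

(a) \emph{Localization.} For now, let $y$ be any point at distance at least $\rho\geq20D$ from $q$, and let $u=\Gamma(\cdot,y)$. Suppose that $u\lesssim\zeta g(\rho)$ on the ball $B$ of radius $\rho/2$ about $x\in q$, where $\zeta\leq1$. By \eqref{decay}, $\zeta=1$ is always admissible. Set $v=u1_B/(\zeta^{0.9}g(\rho))$, so that $0\leq v\lesssim1$.

Apply Lemma~\ref{sublemma} with $M=\xi^{-2}$, $\eps\leq\xi\leq D$, at a point $z$ with $|z-x|\leq5D$. By \eqref{decay}, the first term and the integral over the complement of $B$ are $O(g(\rho)(\xi/\rho)^{10})$. On the other hand $u(z)\lesssim\zeta g(\rho)$. The smaller of these two bounds is $O(\zeta^{0.9}g(\rho)\xi/\rho)$, and therefore
\begin{equation}\label{local}
 v(z)\leq C\xi/D+\xi^{-2}(G_{V+\xi^{-2}}v)(z)\qquad(|z-x|\leq5D).
\end{equation}

(b) \emph{Decay at the square.} We claim that $v(x)\lesssim w_s(x)^{0.9}$. Let $(d,\alpha)$ be either $(D,\kappa)$ or $(d(x),1)$. With $\theta,K,\xi_0$ as in Lemma~\ref{steplemma}, let $N$ be the least constant such that
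\[
 v(z)\leq N\big((|z-x|+\eps+K/s)/d\big)^{0.9\alpha}\quad\text{for all }z.
\]
At a point $z$ of equality, put $\xi=(|z-x|+\eps+K/s)/\theta$. If $\xi\geq d\min\{\xi_0,1/K\}$, then $N$ is bounded in terms of $\theta$.

Otherwise \eqref{local} and Lemma~\ref{steplemma} apply, since $V\geq K\xi^{-1}\delta_q$. The kernel in \eqref{local} has total mass at most $C\theta^\alpha$ and exponential tails on the scale $\xi$. Hence
\[
 N(\theta\xi/d)^{0.9\alpha}\leq C\xi/D+CN(\xi/d)^{0.9\alpha}\,\theta^\alpha\log(1/\theta).
\]
For a fixed small $\theta$ this again gives $N\lesssim1$. The claim follows if $s\eps\leq1$.

If $s\eps>1$, condition on all sites other than $x$. By Brascamp--Lieb, the derivative of the conditional mean of $\vp(x)$ with respect to each neighbor lies in $[0,1/(s\eps)]$. The FKG inequality gives $v(x)\leq(s\eps)^{-1}\sum_{z\sim x}v(z)\lesssim(s\eps)^{-1}(\eps/d)^{0.9\alpha}$, which proves the claim in this case too.

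(c) \emph{Both squares.} Return to the setting of the proposition. Apply (b) with $\zeta=1$ at the square $q'$, to $\Gamma(z,\cdot)$ for each $z\in B$. This shows that $\zeta=w_t(y)^{0.9}$ is admissible in (a). A second application of (b), now at $q$, yields \eqref{surfA}.

(d) \emph{Regularity.} Keep this value of $\zeta$, take $D$ as the unit of length, and let $q$ lie in the plane $z_0=0$. With $J_\xi=(1-\xi^2\Delta)^{-1}$, the bounds \eqref{local} and \eqref{close} give
\begin{equation}\label{submean}
 v\leq J_\xi v+C\xi\qquad\text{on }\{|z-x|\leq5\}.
\end{equation}
Let $\psi\geq0$ be a smooth function of the two tangential variables, equal to $1$ within distance $5/2$ of $x$ and supported within distance $3$. The function $f(\tau)=\int\psi\,v(\tau,\cdot)$ is bounded. It satisfies $f\leq J_\xi f+C\xi$ for $|\tau|\leq3$, where $J_\xi$ now acts in one variable.

Consider the barrier $b(\tau)=|\tau|^{3/4}+N'\eps^{3/4}1_{\tau\neq0}$. For each lattice point $0<|\tau|\leq1$ there is $\xi\in[\eps,|\tau|]$ with $(J_\xi b-b)(\tau)\leq-c|\tau|^{3/4}$. Indeed, by strict concavity we can take for $\xi$ a small fixed multiple of $|\tau|$, provided this is at least $\eps$. For the remaining $\tau$ we take $\xi=\eps$ and choose $N'$ large.

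Let $|\tau_0|\leq2$. If $N$ is large, then $f(\tau)-f(\tau_0)-Nb(\tau-\tau_0)$ is negative for $|\tau-\tau_0|\geq1$. It cannot have a positive maximum at $0<|\tau-\tau_0|<1$, because there we would get $0\leq J_\xi f-f+C\xi\leq N(J_\xi b-b)+C\xi<0$. So it is nowhere positive, and $(J_\xi f-f)(\tau_0)\lesssim\xi^{3/4}$. Together with the sign information in \eqref{submean}, this yields
\[
 \int\psi\,|J_\xi v-v|(\tau_0,\cdot)\lesssim\xi^{3/4}\qquad(|\tau_0|\leq2).
\]

Finally, $J_\xi-J_{2\xi}=\frac34J_\xi(1-J_{2\xi})$, and $\nabla J_\xi$ has $L^1$ norm $O(1/\xi)$ with exponential tails. Summing over dyadic scales gives $\int_q|\nabla J_\xi v|\lesssim\xi^{-1/4}$. The Poincar\'e inequality on each cell now proves \eqref{surfB}.
\end{proof}

\section{Conditioning on a surface}\label{condsec}

We now turn these bounds on covariances into bounds on arbitrary functions of the field. A \emph{surface} $S$ is a finite union of squares, of axis-parallel planes at dyadic positions, and of such planes with a square removed. On the torus, each plane is accompanied by the full opposite plane, so that it separates. We tile $S$ by squares of a common side, as small as needed, and put $L^2(S)=\bigoplus_qL^2(q)$. The field on $S$ is denoted by $\vp_S$.

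Let $\nu$ be a tilt of mass $V$. To \emph{observe} $S$ means to reveal the process $Y_s=s\vp_S+W_s$, where $W$ is an independent standard Brownian motion in $L^2(S)$. By Bayes' formula, the conditional law $\nu_s$ at time $s$ depends only on $Y_s$ and is a tilt of mass $V+s\delta_S$, with $\delta_S=\sum_q\delta_q$. The filtering equation\cite{LS} reads
\begin{equation}\label{filter}
 d\nu_s(X)=\big\langle\Cov_{\nu_s}(X,\vp_S),\,d\tilde W_s\big\rangle_{L^2(S)},\qquad\nu_\infty(X)=\E_\nu[X\,|\,\vp_S],
\end{equation}
where $\tilde W$ is again a Brownian motion.

Let $S,S'$ be surfaces at positive distance, tiled by squares of sides $D,D'$ so small that Proposition~\ref{surfprop} applies. Let $\mathbf g$ be the matrix with entries $g(\dist(q,q'))$, and set
\begin{equation}\label{abdef}
 a=CDD'\|\mathbf g\|^2,\qquad b=CDD'\|\mathbf g\|_{\mathrm{HS}}^2 .
\end{equation}
By Schur's test, $a$ is bounded uniformly in $n$. So is $b$ if one of the surfaces is bounded. Define the probability density $\pi(s)=\kappa'D(1+sD)^{-1-\kappa'}$, and $\pi'$ likewise. For a suitable $C$ in \eqref{abdef}, the estimates \eqref{wint} and \eqref{surfA} show that every tilt of mass at least $s\delta_S+t\delta_{S'}$ satisfies
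\begin{equation}\label{ophs}
 \|\Gamma\|^2\leq a\,\pi(s)\pi'(t),\qquad\|\Gamma\|_{\mathrm{HS}}^2\leq b\,\pi(s)\pi'(t),
\end{equation}
with $\Gamma$ regarded as an operator from $L^2(S)$ to $L^2(S')$.

Suppose that $\nu$ has mass at least $s\delta_S$, that $\Theta$ is a function of $\vp_{S'}$, and that $f\in L^2(S)$. In $\Cov_\nu(\Theta,\vp(f))$ we may replace $\vp(f)$ by $\E_\nu[\vp(f)|\vp_{S'}]$. We compute the variance of the latter by observing $S'$, and write $\Gamma_t$ for the covariance at time $t$. This gives
\begin{equation}\label{key}
 |\Cov_\nu(\Theta,\vp(f))|^2\leq\Var_\nu\Theta\int_0^\infty\E\|\Gamma_tf\|_{L^2(S')}^2\,dt\leq a\,\pi(s)\|f\|^2\Var_\nu\Theta .
\end{equation}

We draw three conclusions from these bounds.

\begin{prop}\label{varprop}
For every tilt $\nu$ and every function $\Theta$ of $\vp_{S'}$, one has $\Var_\nu\Theta\leq e^a\,\E_\nu\Var_\nu(\Theta\,|\,\vp_S)$.
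\end{prop}

\begin{proof}
Observe $S$ and put $v(s)=\E\Var_{\nu_s}\Theta$. By \eqref{filter} and \eqref{key}, $-v'\leq a\pi v$.
\end{proof}

\begin{prop}\label{densprop}
Let $k$ be the density of the joint law of $(\vp_S,\vp_{S'})$ under a tilt $\nu$, relative to the product of its marginals. If $a\leq1/84$, then $\E_\nu k^\alpha\leq e^{21b}$ for $|\alpha|\leq3$.
\end{prop}

\begin{proof}
Observe $S$, and let $Z_s=\E[\vp_S|Y_s,\vp_{S'}]-\E[\vp_S|Y_s]$. This is the change in the drift of $Y$ caused by knowledge of $\vp_{S'}$. The path $Y$ determines $\vp_S$, so Girsanov's formula gives
\[
 \log k=\int_0^\infty\langle Z_s,d\hat W_s\rangle+\frac12\int_0^\infty\|Z_s\|^2ds
\]
with a Brownian motion $\hat W$. We split off an exponential supermartingale by Cauchy--Schwarz, use $2\alpha^2+\alpha\leq21$, and apply Jensen's inequality:
\[
 (\E k^\alpha)^2\leq\E\exp\Big(21\int_0^\infty\|Z_s\|^2ds\Big)\leq\int_0^\infty\pi(s)\,\E\exp\big(21\|Z_s\|^2/\pi(s)\big)\,ds .
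\]

Fix $s$ and observe $S'$ under $\nu_s$. Then $Z_s/\sqrt{\pi(s)}$ is the terminal value of a martingale $M_t$ with $M_0=0$. By \eqref{ophs}, its diffusion coefficient has squared operator norm at most $a\pi'(t)$ and squared Hilbert--Schmidt norm at most $b\pi'(t)$. Put $u(t)=\int_t^\infty\pi'$ and $c(t)=(1/21-2au(t))^{-1}\leq42$. By It\^o's formula, $\exp(c(t)\|M_t\|^2+42b\,u(t))$ is a supermartingale. The last expectation above is therefore at most $e^{42b}$.
\end{proof}

A \emph{cylinder function on} a set $U$ is a bounded continuous function of finitely many averages of $\vp$ over squares in $U$. It makes sense both under $\mu_n$ and under $\mu$. The next result shows that degrees of freedom at the lattice scale carry no information over a finite distance.

\begin{prop}\label{fellerprop}
Let $S'$ be bounded and $\eta>0$. There is a finite set of cylinder functions on $S$ with the following property. For all large $n$ and every function $|\Theta|\leq1$ of $\vp_{S'}$, the variable $\E_{\mu_n}[\Theta|\vp_S]$ lies within $L^2$ distance $\eta$ of this set.

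If $S$ is also bounded, the same functions, evaluated on $\vp^{(r)}$, serve for $rS$ and $rS'$, for all $r=2^{-j}$.
\end{prop}

\begin{proof}
Observe $S$ and write $m(Y_s)=\E[\Theta|Y_s]$. By \eqref{filter} and \eqref{key}, its squared distance from $\E[\Theta|\vp_S]$ is at most $a\int_s^\infty\pi$. Fix $s$ so that this is small. The average over the noise, $F(\vp_S)=\E_Wm(s\vp_S+W_s)$, is at least as close, and $|F|\leq1$.

At any configuration, the gradient $u$ of $F$ is $s$ times an average of covariances $\Cov_\nu(\Theta,\vp_S)$. The first inequality in \eqref{key} and Proposition~\ref{surfprop} give
\[
 \sup_q|u|\leq C_q,\qquad\int_q|u-\Pi_\xi u|\leq C_q\,\xi^{3/4},
\]
where $C_q$ decreases exponentially with the distance of $q$ from $S'$. We have $\langle u,(\Pi_{\xi/2}-\Pi_\xi)\vp\rangle=\langle u-\Pi_\xi u,\Pi_{\xi/2}\vp\rangle$. Hence, for a finite union $S_0$ of squares of $S$,
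\[
 |F(\vp_S)-F(1_{S_0}\Pi_\xi\vp_S)|\lesssim\sum_qC_q\sum_{\xi'\leq\xi}\xi'^{\,3/4}\sup_q|\Pi_{\xi'/2}\vp|+\sum_{q\not\subset S_0}C_q\sup_q|\Pi_\xi\vp| .
\]
By \eqref{decay} and \eqref{subgauss}, $\E\sup_q|\Pi_\xi\vp|\lesssim\xi^{-1/2}\log(2/\xi)$. The right-hand side thus has small expectation if we first take $\xi$ small and then $S_0$ large.

The functions $F(1_{S_0}\Pi_\xi\vp_S)$ depend on a fixed finite set of averages, and are uniformly bounded and uniformly Lipschitz. Tightness and the Arzel\`a--Ascoli theorem provide the finite set. For bounded $S$ no exponential decay is needed, and the remaining bounds are invariant under the scaling \eqref{scaled}.
\end{proof}

We can now remove the lattice. Let $\fcal(U)$ be the $\sigma$-algebra generated under $\mu$ by the cylinder functions on $U$, and let $\E_U$ be the corresponding conditional expectation. For $X_n\in L^2(\mu_n)$ and $X\in L^2(\mu)$, write $X_n\to X$ if for each $\eta>0$ some cylinder function $F$ satisfies $\|X-F\|_2\leq\eta$ and $\limsup_n\|X_n-F\|_2\leq\eta$.

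\begin{cor}\label{limitcor}
If $X_n\to X$ and $S$ is a surface, then $\E_{\mu_n}[X_n|\vp_S]\to\E_SX$. In particular, regions separated by $S$ are conditionally independent under $\mu$, given $\fcal(S)$.
\end{cor}

\begin{proof}
Cylinder functions whose squares avoid $S$ are dense, so we may assume that $X_n=X$ is such a function. Apply Proposition~\ref{fellerprop}, with $S'$ the union of its squares. It shows that every subsequence of the conditional expectations has a further subsequence converging to an $\fcal(S)$-measurable limit. Testing against cylinder functions on $S$ identifies the limit as $\E_SX$. The Markov property is then inherited from the lattice.
\end{proof}

By approximation with cylinder functions, Proposition~\ref{fellerprop} also holds for $\mu$.

\section{Local observables as random variables}\label{obssec}

Our next task is to bring bounded operators in Minkowski space within reach of these estimates. Let $P_\tau$ be the Euclidean plane $x_0=\tau$. By the Markov property,\cite{Nel} we have $\hcal=L^2(\fcal(P_0))$, $\Omega=1$ and $e^{-\tau H}v=\E_{P_0}v^\tau$, where $v^\tau$ is the translate of $v$ to $P_\tau$.

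The time-zero field $\phi(0,f)$ acts by multiplication. Multiple reflections\cite{GJ} and \eqref{subgauss} show that $\phi(0,f)e^{-\tau H}$ is bounded, continuously in $f$. Hence the vectors of bounded energy form a core on which $\phi(0,f)$ is a strong limit of fields smeared in space-time. Its bounded functions therefore belong to $\afk(\ocal)$ whenever $\{0\}\times\supp f\subset\ocal$.

For $r=2^{-j}$ put $Q_r=[-r,r]^3$ and $\kcal_r=L^2(\fcal(\partial Q_r))$. Let $S'=\partial Q_r$, and let $S$ be the boundary or a horizontal section of $Q_{r/L}$. Then $a,b\lesssim1/L$ in \eqref{abdef}. We fix a power of two $L$ so large that Proposition~\ref{densprop} applies to these pairs.

Let $A\in\afk(r/4L)$ and $A(t)=e^{itH}Ae^{-itH}$. An \emph{exterior product} is a variable $\Theta=\prod_{i=1}^kv_i^{\tau_i}$, where $\tau_1<\dots<\tau_k$ are dyadic and each $v_i^{\tau_i}$ is a cylinder function on $P_{\tau_i}\setminus Q_r$. Exterior products are total in the $L^2$ space of the closed exterior of $Q_r$. For $z=t+i\tau$ with $\tau_j\leq\tau\leq\tau_{j+1}$, we insert $A$ into such a product by setting
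\begin{equation}\label{insert}
 I_z(\Theta)=\big(\Omega\,\big|\,v_1e^{-(\tau_2-\tau_1)H}\cdots v_j\,e^{-(\tau-\tau_j)H}A(t)\,e^{-(\tau_{j+1}-\tau)H}v_{j+1}\cdots v_k\Omega\big).
\end{equation}
Here the $v_i$ act by multiplication, and the cases $\tau<\tau_1$ and $\tau>\tau_k$ are defined in the same way.

\begin{thm}\label{bridgethm}
For $A\in\afk(r/4L)$ there is a unique $X_r(A)\in\kcal_r$ such that $\E[X_r(A)\Theta]=I_0(\Theta)$ for all exterior products. It satisfies $\|X_r(A)\|_2\leq C\|A\|$, with $C$ independent of $r$.
\end{thm}

\begin{proof}
We let $z$ vary in the square $|t|,|\tau|<r/4L$ and write $Q=Q_r$.

(a) \emph{Analyticity.} The function $z\mapsto I_z(\Theta)$ is analytic between the lines $\tau=\tau_j$ and continuous up to them. If $|\tau_j|<r$, then $v_j$ is localized outside $[-r,r]^2$ and commutes with $A(t)$. The values on both sides of each line therefore agree, and $I_z(\Theta)$ is analytic throughout.

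(b) \emph{Reduction to a trace norm.} Let $\Theta$ be a linear combination of exterior products, and let $\tau$ be dyadic and different from all their times. With $S_\tau=\partial Q\cup(P_\tau\setminus Q)$, we claim that
\begin{equation}\label{bridge}
 |I_z(\Theta)|\leq C\|A\|\,\|\E_{S_\tau}\Theta\|_2 .
\end{equation}
Write $\Theta=\sum_iF_i^-F_i^+$, with factors below and above $P_\tau$, and put $u_i^\pm=\E_{P_\tau}F_i^\pm$. After translation to $P_0$, we have $I_z(\Theta)=\sum_i(\bar u_i^-|A(t)u_i^+)$.

Split $P_\tau$ into the square $S=P_\tau\cap Q_{r/L}$ and its closed complement $S^c$. By locality, $A(t)$ commutes with $L^\infty(\fcal(S^c))$. It is therefore a direct integral, over the configurations on $S^c$, of operators of norm at most $\|A\|$. Consequently
\begin{equation}\label{trace}
 |I_z(\Theta)|\leq\|A\|\;\E\,\Big\|\sum_i|u_i^+)(\bar u_i^-|\Big\|_{\mathrm{tr}},
\end{equation}
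where the trace norm is taken in each fiber. This trace norm is a continuous function of the two Gram matrices $\E_{S^c}[\bar u_i^\pm u_j^\pm]$. By Corollary~\ref{limitcor}, it suffices to bound the expectation in \eqref{trace} on the lattice.

(c) \emph{The lattice bound.} Fix the field on $S^c$. Let $\omega$ denote the field on $S$, and $y_\pm$ the field on the parts of $\partial Q$ above and below $P_\tau$. Let $k_\pm(\omega,y_\pm)$ be the density of the pair $(\omega,y_\pm)$ relative to the product of its marginals. In this step, $dy_\pm$ denotes the marginal law of $y_\pm$, and norms and scalar products refer to the variable $\omega$.

Let $\vartheta(y_-,y_+)=\E[\Theta|\vp_{S_\tau}]$. By the Markov property, the operator in \eqref{trace} equals
\[
 \int\vartheta(y_-,y_+)\,|k_+)(k_-|\,dy_-dy_+ ,
\]
and the joint law of $(y_-,y_+)$ is $(k_-|k_+)\,dy_-dy_+$. By Cauchy--Schwarz, the squared trace norm is at most
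\[
 \E\big[|\vartheta|^2\,\big|\,\vp_{S^c}\big]\int\frac{\|k_-\|^2\|k_+\|^2}{(k_-|k_+)}\,dy_-dy_+ .
\]
Jensen's inequality gives $(k_-|k_+)^{-1}\leq\|k_-^{-1}\|\,\|k_+^{-1}\|$. The last integral is thus bounded by
\[
 \prod_\pm\Big(\int k_\pm^4\,d\omega\,dy_\pm\Big)^{1/2}\Big(\int k_\pm^{-2}\,d\omega\,dy_\pm\Big)^{1/2}.
\]
The $k_\pm$ are partial averages of the density for the pair $(S,\partial Q)$. By convexity and Proposition~\ref{densprop} with $\alpha=\pm3$, the product is bounded, uniformly in the field on $S^c$. This proves \eqref{bridge}.

(d) \emph{Localization on the cube.} By continuity, $|I_z(\Theta)|\leq C\|A\|\|\Theta\|_2$ for all $z$. So $I_z(\Theta)=\E[X(z)\Theta]$ for a bounded analytic function $X(z)$ with values in the $L^2$ space of the exterior. By \eqref{bridge}, $X(z)$ is $\fcal(S_\tau)$-measurable on the line $\operatorname{Im}z=\tau$, for each dyadic $\tau$. By analyticity this remains true for all $z$. Hence $X=X(0)$ is measurable both for $\fcal(S_0)$ and for $\fcal(S_\tau)$, with some $\tau\neq0$.

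Apply Proposition~\ref{varprop} to the planes $P_0$ and $P_\tau$, with the field frozen on $\partial Q$. Averaging over the frozen values and using Corollary~\ref{limitcor}, we get
\[
 \|X-\E_{\partial Q}X\|_2^2\leq C_\tau\|X-\E_{\partial Q\cup P_0}X\|_2^2=0 .
\]
Thus $X\in\kcal_r$. Uniqueness holds because exterior products are total.
\end{proof}

By uniqueness, $X_{r'}(A)=\E_{\partial Q_{r'}}X_r(A)$ for $r'\geq r$. The functionals $A\mapsto\E[X_r(A)\Theta]$ with $\Theta\in\kcal_r$ are normal, since they are norm limits of linear combinations of the functionals \eqref{insert}.

We also need the way back from random variables to operators. For $X\in\kcal_r$ and $\beta>r$ a power of $2$, define a form $X[\beta]$ on bounded $v,v'\in\hcal$ by
\[
 (v|X[\beta]v')=\E\big[\bar v^{-\beta}\,X\,v'^{\,\beta}\big].
\]
This form does not change if $X$ is replaced by $\E_{\partial Q_{r'}}X$ with $r\leq r'<\beta$. Increasing $\beta$ multiplies it on both sides by the semigroup. By \eqref{insert},
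\begin{equation}\label{sandwich}
 X_r(A)[\beta]=e^{-\beta H}Ae^{-\beta H}.
\end{equation}

\begin{prop}\label{energyprop}
There is $c_0>0$ such that $\|X[\beta]\|\lesssim\|X\|_2$ whenever $X\in\kcal_r$, $\beta\leq1$ and $r\leq c_0\beta^2$.
\end{prop}

\begin{proof}
It suffices to consider a cylinder function $X$ with $\|X\|_2=1$. By the Markov property,
\[
 \big(v\,\big|\,(X[\beta]^*X[\beta])^{N}v\big)\leq\|v\|_\infty^2\,\E\prod_{j=1}^{2N}|X_j|,
\]
where $X_j$ is the translate by $2\beta j$, in Euclidean time, of $X$ or of its mirror image. Bounded vectors are dense, so by the spectral theorem it is enough to bound the last expectation by $C^N$. We do this on the lattice.

Let $S$ and $S'$ be the unions of the corresponding translates of $\partial Q_r$ and of $\partial Q_\beta$. Tile them with $D=r$ and $D'=\beta/64$. Then $\|\mathbf g\|\lesssim\beta^{-1}\log(2/\beta)$ and $\|\mathbf g\|_{\mathrm{HS}}^2\lesssim N\beta^{-2}$. Hence $b\lesssim N$, and $a\leq1/84$ if $c_0$ is small.

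Given $\vp_{S'}$, the $X_j$ are independent. For every configuration $y$ on $S'$ we therefore have
\[
 \E\prod_j|X_j|=\E\Big[k^{-1}\prod_j|X_j|\,\Big|\,y\Big]\leq\E[k^{-2}|y]^{1/2}\prod_j\E\big[|X_j|^2\big|y\big]^{1/2}.
\]
By Markov's inequality and Proposition~\ref{densprop}, we can choose $y$ with $\E[k^{-2}|y]\leq3e^{21b}$ and $\sum_j\E[|X_j|^2|y]\leq7N$. The inequality between geometric and arithmetic means completes the proof.
\end{proof}

\section{The field content}\label{fieldsec}

We now follow an observable from small to large scales. Put $r_j=L^{-j}$. From here on we abbreviate $\kcal_j=\kcal_{r_j}$ and $X_j(A)=X_{r_j}(A)$, and we set $\afk_j=\afk(r_j/4L)$. Let $T_j:\kcal_{j+1}\to\kcal_j$ be the conditional expectation, and $T_{ij}=T_i\cdots T_{j-1}$. Thus $X_i(A)=T_{ij}X_j(A)$ for $A\in\afk_j$ and $i\leq j$.

The expected limit of $T_j$ is the corresponding map of the massless Gaussian field. Write $\E^0$ for its expectation and $\kcal$ for its $L^2$ space on $\partial Q_1$. Define $T$ on $\kcal$ by $TF=\E^0_{\partial Q_1}F(\vp^{(1/L)})$.

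\begin{lemm}\label{freelemma}
The operator $T$ is compact. Its nonzero eigenvalues are $L^{-k/2}$, $k\geq0$, with algebraic multiplicities $d_k$. The eigenvectors have the same correlations with fields outside $Q_1$ as the Wick polynomials of dimension $k/2$ at the origin. Moreover, $\E^0_{P_2}$ is injective on $\kcal$.
\end{lemm}

\begin{proof}
The space $\kcal$ is the Fock space over the space $\hfk$ of finite energy potentials that are harmonic off $\partial Q_1$. An element of $\hfk$ is determined by its restriction to $Q_1$. The operator $T$ is the second quantization of a compact operator $t$ with $\|t\|<1$, given by
\[
 (t^*h)(x)=L^{-1/2}h(x/L)\qquad(x\in Q_1).
\]
Hence $T$ is compact.

Homogeneous harmonic polynomials of degree $l$ are eigenvectors of $t^*$ with eigenvalue $L^{-l-1/2}$. On the functions vanishing to order $l$ at the origin, $t^*$ has spectral radius at most $L^{-l-1/2}$. This accounts for the whole nonzero spectrum. The eigenvectors of $t$ represent the derivatives of $h$ at $0$, and their symmetric tensor products give the assertions about $T$.

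A potential in $\hfk$ that vanishes on $P_2$ vanishes beyond $P_2$. By unique continuation it vanishes outside $Q_1$, and hence everywhere. Injectivity is preserved by second quantization, which proves the last statement.
\end{proof}

For a function $F$ of the field, write $F_j=F(\vp^{(r_j)})$. Scalar products of such variables converge to their Gaussian values. By Gram--Schmidt orthogonalization and a diagonal argument, there are unitaries $U_j:\kcal\to\kcal_j$ such that $\|U_jF-F_j\|_2\to0$ for every cylinder function $F$ on $\partial Q_1$. We use them to identify each $\kcal_j$ with $\kcal$.

\begin{lemm}\label{normlemma}
With this identification, $\|T_j-T\|\to0$.
\end{lemm}

\begin{proof}
Convergence of $\vp^{(r)}$ gives $T_j\to T$ weakly. By Proposition~\ref{densprop}, the kernels of $T_j$ are bounded in $L^4$ of the product measure. So $T_j$ and $T_j^*$ are uniformly bounded from $L^{4/3}$ to $L^2$. A unit vector of $L^2$ differs from a function bounded by $N$ by at most $N^{-1/2}$ in $L^{4/3}$.

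Proposition~\ref{fellerprop} therefore provides, for each $\eta>0$, an orthogonal projection $\Pi$ of finite rank such that $\|(1-\Pi)T_j\|$ and $\|T_j(1-\Pi)\|$ are at most $\eta$ for large $j$. The same bounds pass to the weak limit $T$, and $\Pi T_j\Pi\to\Pi T\Pi$ in norm.
\end{proof}

Fix $\gamma>0$ with $2\gamma\notin\mathbb{N}$. Choose $0<\gamma_1<\gamma<\gamma_2$ such that $[\gamma_1,\gamma_2]$ contains no multiple of $\frac12$. Let $p$ be the spectral projection of $T$ for the eigenvalues greater than $L^{-\gamma}$. Its rank is $N=\dim\wcal_\gamma$.

\begin{lemm}\label{splitlemma}
For large $j_0$ there are projections $p_j$ of rank $N$, $j\geq j_0$, such that $T_jp_{j+1}=p_jT_j$ and, for $j_0\leq i\leq j$,
\begin{equation}\label{dichotomy}
 \|T_{ij}(1-p_j)\|\lesssim(r_j/r_i)^{\gamma_2},\qquad\|T_{ij}X\|\gtrsim(r_j/r_i)^{\gamma_1}\|X\|\quad(X\in\img p_j).
\end{equation}
By choice of $j_0$, $\sup_j\|p_j-p\|$ can be made arbitrarily small.
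\end{lemm}

\begin{proof}
We use Mather's device of a weighted shift.\cite{Mat} Replace $T_j$ by $T$ for all integers $j<j_0$, and consider $(\mathbf TX)_j=T_jX_{j+1}$ on $\ell^2(\mathbb{Z},\kcal)$. This is a small perturbation of the tensor product of $T$ with the shift, whose spectrum consists of $0$ and the circles of radii $L^{-k/2}$. Hence the spectrum of $\mathbf T$ avoids the annulus $L^{-\gamma_2}\leq|z|\leq L^{-\gamma_1}$, and the Riesz projection for the outer part is close to $1\otimes p$.

Conjugation with $(X_j)\mapsto(e^{ij\theta}X_j)$ multiplies $\mathbf T$ by a phase and leaves this projection fixed. So the projection is diagonal, and we call its entries $p_j$. The spectral radius formula, applied to the inner part of $\mathbf T$ and to the inverse of its outer part, gives \eqref{dichotomy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We construct an expansion with $N$ terms, and then show that it cannot be shortened.

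(a) \emph{The expansion.} Choose a basis $e_1,\dots,e_N$ of $\img p_{j_0}$. For $j\geq j_0$, let $e_k^j\in\img p_j$ be the unique vector with $T_{j_0j}e_k^j=e_k$. By \eqref{dichotomy}, $\|e_k^j\|\lesssim r_j^{-\gamma_1}$.

For $\beta\leq1$ a power of $2$, let $i=i(\beta)\geq j_0$ be minimal with $r_i\leq c_0\beta^2$. The formula
\[
 e^{-\beta H}\phi_ke^{-\beta H}=e_k^i[\beta]
\]
defines a form $\phi_k$ independent of $\beta$. By Proposition~\ref{energyprop}, the operator on the right has norm $O(\beta^{-2\gamma_1})$.

Define normal functionals $\sigma_k$ on $\afk_{j_0}$ by $p_{j_0}X_{j_0}(A)=\sum_k\sigma_k(A)e_k$, and extend them normally to all bounded operators. For $A\in\afk_j$ we then have
\begin{equation}\label{coeff}
 p_jX_j(A)=\sum_k\sigma_k(A)\,e_k^j .
\end{equation}
Let $\|A\|\leq1$ and $B=A-\sum_k\sigma_k(A)\phi_k$. If $i\leq j$, then by \eqref{sandwich}, Proposition~\ref{energyprop} and \eqref{dichotomy},
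\[
 \|e^{-\beta H}Be^{-\beta H}\|=\big\|\big(T_{ij}(1-p_j)X_j(A)\big)[\beta]\big\|\lesssim r_j^{\gamma_2}\beta^{-2\gamma_2}.
\]
If $i>j$, then $r_j>c_0\beta^2$ and the norm is $O(\beta^{-2\gamma_1})$. In both cases it is $O(r_j^{\gamma_2}\beta^{-4\gamma_2})$.

Now decompose the spectrum of $H$ dyadically, and for each pair of blocks let $1/\beta$ be the larger energy. For $\ell>4\gamma_2$ the resulting sums converge, and we obtain $\lnorm{\phi_k}<\infty$ and $\lnorm{B}\lesssim r_j^{\gamma_2}$. This proves \eqref{mpsc} with $N$ terms. Hence $N_\gamma\leq N$, and the phase space condition holds.

(b) \emph{Independence and spin of the forms.} Consider monomials $v$ in time-zero fields whose test functions have definite angular momentum. They are total in the Gaussian theory. By Lemma~\ref{freelemma} we can select $v_1,\dots,v_N$ such that the correlations with their translates to $P_2$ form coordinates on $\img p$. Up to a common sign, the angular momenta of the $v_a$ are then the weights of spatial rotations on $\wcal_\gamma$.

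If $j_0$ and $j$ are large, the rescaled monomials $v_{a,j}$ give coordinates on $\img p_j$ in the same way. The coordinates of $\sum_kc_ke_k^j$ are
\[
 \Big(\Omega\,\Big|\sum_kc_k\phi_k\,e^{-2r_jH}v_{a,j}\Big),\qquad a=1,\dots,N.
\]
Thus the $\phi_k$ are linearly independent. Once we know that they span $\Phi_\gamma$, this formula shows that $\Phi_\gamma$ and $\wcal_\gamma$ have the same weights. In $2+1$ dimensions, these weights determine a finite-dimensional representation of the Lorentz group.

(c) \emph{Observables reach all of $\kcal$.} Let $\mathcal D\subset\kcal$ be the linear space of weak limits of $X_j(A_j)$, for bounded sequences $A_j\in\afk_j$. We claim that $\mathcal D$ is dense.

Take real step functions $f_1,\dots,f_k$ supported in the disc of radius $1/8L$, and times $|t_a|<1/8L$. Put
\[
 W_j(t)=\prod_{a=1}^k\exp\Big(ir_j^{1/2}\int\phi(r_jt_a,r_j\mathbf x)f_a(\mathbf x)\,d^2x\Big)\in\afk_j .
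\]
Let $F=e^{i\vp(f)}$ with a real step function $f$ on $P_2$. Then $\E[X_j(W_j(t))F_j]$ is the boundary value of a function that is analytic and bounded by $1$ in the tube $\operatorname{Im}t_1<\dots<\operatorname{Im}t_k<2$. At $t=i\tau$ this function is a Euclidean expectation, and it converges to
\[
 Z(\tau)\,\E^0[F]\,\exp\Big(-\sum_a\int f_a\,h_f(\tau_a,\cdot)\Big).
\]
Here $h_f$ is the Newtonian potential of $f$, and $Z(\tau)=\E^0\prod_ae^{i\vp(\tau_a,f_a)}$. By Vitali's theorem the convergence extends to the tube, and the boundary values converge weak-$*$.

For real $t$, the factor $Z(-it)$ is continuous and nonzero. Harmonic functions extend to a complex neighborhood, so $h\mapsto\sum_a\int f_a\,h(-it_a,\cdot)$ is continuous on $\hfk$. Let $u$ be the vector of the complexification of $\hfk$ that represents it. The limiting boundary value is then $Z(-it)\,\E^0[\,{:}e^{i\vp(u)}{:}\,F]$.

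The vectors $\E^0_{\partial Q_1}F$ are total in $\kcal$ by Lemma~\ref{freelemma}. They are norm limits of $\E_{\partial Q_{r_j}}F_j$ by Proposition~\ref{fellerprop}. Averaging $W_j(t)$ over small sets of times therefore shows that ${:}e^{i\vp(u)}{:}$ lies in the closure of $\mathcal D$.

The vectors $u$ so obtained form a real linear space. It is total, since an analytic function vanishing on an open piece of Minkowski space is zero. The corresponding Wick exponentials are then total in $\kcal$, and the claim follows.

(d) \emph{Minimality.} Choose $N$ vectors in $\mathcal D$ whose images under $p$ form a basis of $\img p$. If $j_0$ is large, the associated sequences of observables show that, for all large $j$, each $X\in\img p_j$ equals $p_jX_j(A)$ for some $A\in\afk_j$ with $\|A\|\lesssim\|X\|$. Apply this to $X=\sum_k\bar c_ke_k^j$. By \eqref{coeff}, for every $(c_k)\neq0$,
\begin{equation}\label{lower}
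 \Big\|\sum_kc_k\sigma_k\big|_{\afk_j}\Big\|\gtrsim r_j^{\gamma_1}.
\end{equation}

By (b), there are functionals $\omega_1,\dots,\omega_N$ of bounded energy with $\omega_k(\phi_l)=\delta_{kl}$. Suppose \eqref{mpsc} held with fewer than $N$ forms. A nontrivial combination $\omega=\sum c_k\omega_k$ would annihilate all of them, so that $\|\omega|_{\afk_j}\|=o(r_j^\gamma)$. But on $\afk_j$ we have $\omega=\sum c_k\sigma_k+O(r_j^{\gamma_2})$ by (a), which contradicts \eqref{lower}. Hence $N_\gamma=N$, the $\phi_k$ span $\Phi_\gamma$, and (b) completes the proof.
\end{proof}

The results of Ref.~\onlinecite{BosOPE} now apply to the model. For example, let $\phi_1,\phi_2\in\PhiFH$ and $\alpha>0$. Then there are $\gamma$ and $\ell$ such that $\phi_1(x)\phi_2(y)$ is within $o((|x|+|y|)^\alpha)$ of $\Phi_\gamma$ in the norm $\lnorm{\cdot}$, as $x,y\to0$ with spacelike separation whose distance from the light cone is comparable to $|x|+|y|$.

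Finally, the restriction to polynomial energy bounds in the definition of $\PhiFH$ loses nothing.

\begin{cor}
Let $\chi$ be a tempered, translation covariant Wightman field on $\hcal$. Suppose that the closure of $\chi(f)$ is affiliated with $\afk(\ocal)$ whenever $\supp f\subset\ocal$. Then there is $\phi'\in\PhiFH$ such that the closures of $\chi(f)$ and $\phi'(f)$ agree on $\afk(\ocal)'\Omega$.
\end{cor}

\begin{proof}
By covariance and temperedness, $\chi(0)\Omega$ exists as a generalized vector with $R^\ell\chi(0)\Omega\in\hcal$ for large $\ell$. Let $f_r$ be a rescaled approximate identity supported in the double cone of radius $r$. The norms $\|\chi(f_r)^*\chi(f_r)\Omega\|$ grow at most like a power of $1/r$. Truncating the polar decomposition, as in Lemma~3.5 of Ref.~\onlinecite{Bos}, we get $A_r\in\afk(r)$ with $\|A_r\|=O(r^{-\gamma})$ for some $\gamma$ and $\|(A_r-\chi(f_r))\Omega\|\to0$.

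By \eqref{mpsc}, the distance of $R^\ell A_r\Omega$ from the finite-dimensional space $R^\ell\Phi_\gamma\Omega$ tends to $0$. Thus $\chi(0)\Omega=\phi'\Omega$ for some $\phi'\in\Phi_\gamma$. It follows that $\chi(f)\Omega=\phi'(f)\Omega$, and both closures are affiliated with $\afk(\ocal)$.
\end{proof}

\section{Conclusions and Outlook}\label{outlooksec}

We have shown that the microscopic phase space condition is compatible with interaction. In the massive symmetric phase of $\vp^4_3$, all bounded observables in a small region can be expanded in pointlike fields. The interaction neither adds fields to the free list nor removes any, and it leaves their spins and short distance exponents unchanged.

The theorem does not determine $N_\gamma$ when $2\gamma$ is an integer. By monotonicity it lies between $\sum_{k<2\gamma}d_k$ and $\sum_{k\leq2\gamma}d_k$; the exact value depends on corrections smaller than any power. Nor do we claim that the expansion \eqref{expansion} converges.

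Bounded susceptibility is used to control infinite planes and the chain of cubes in Proposition~\ref{energyprop}. The critical point and the broken phase would require other arguments there. The ferromagnetic nature of the interaction enters through \eqref{dss} and \eqref{skeleton}. Given the conclusions of Sec.~\ref{condsec} and locality of the time-zero field, the proof of Theorem~\ref{bridgethm} uses no further property of the model. It may therefore be useful in other Markov field theories, including those whose short distance limit is not Gaussian.

\appendix*

\section{The massless free field}

\renewcommand{\thethm}{A.\arabic{thm}}
\setcounter{thm}{0}

Some infrared assumption in Theorem~\ref{mainthm} cannot be avoided if the free case is to be included, as the following example shows.

\begin{prop}
For the massless free scalar field in $2+1$ dimensions, $N_0=\infty$.
\end{prop}

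\begin{proof}
In two space dimensions there are test functions $u$, equal to $1$ on the unit disc, with arbitrarily small Dirichlet integral. Dilating $u$ preserves this integral and makes $\int|\mathbf p|^{k+1}|\hat u|^2$ as small as we wish for finitely many $k\geq2$.

Let $\omega_c$ be the coherent state with Cauchy data $(cu,0)$. On $\afk(1)$ it is the vacuum shifted by the constant $c$. The $k$th cumulant of $H$ in this state is proportional to $c^2\int|\mathbf p|^{k+1}|\hat u|^2$. For any given $\ell$, we can therefore choose $u$, depending on $c$, so that $\omega_c(R^{-2\ell})$ is bounded uniformly in $c\in\mathbb{R}$.

Let $f$ be a real test function in the unit double cone with $\int f=1$, and put $f_r=r^{-3}f(\cdot/r)$. The unitaries $A_l=\exp(ilr^{1/2}\phi(f_r))$ lie in $\afk(r)$, and
\[
 \omega_{k/\sqrt r}(A_l)=e^{ikl}\,e^{-l^2\|\phi(f)\Omega\|^2/2},\qquad k,l=0,\dots,N .
\]
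This matrix does not depend on $r$, and it is invertible by Vandermonde's formula. If \eqref{mpsc} held with $\gamma=0$ and $N$ terms, it would be a limit of matrices of rank at most $N$, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Wil} K.~G. Wilson, Phys. Rev. \textbf{179}, 1499 (1969).

\bibitem{Haa} R.~Haag, \emph{Local Quantum Physics}, 2nd ed. (Springer, Berlin, 1996).

\bibitem{FH} K.~Fredenhagen and J.~Hertel, Commun. Math. Phys. \textbf{80}, 555 (1981).

\bibitem{HO} R.~Haag and I.~Ojima, Ann. Inst. Henri Poincar\'e A \textbf{64}, 385 (1996).

\bibitem{Bos} H.~Bostelmann, \emph{Phase space properties and the short distance structure in quantum field theory}, J. Math. Phys. \textbf{46}, 052301 (2005), arXiv:math-ph/0409070.

\bibitem{BosOPE} H.~Bostelmann, \emph{Operator product expansions as a consequence of phase space properties}, J. Math. Phys. \textbf{46}, 082304 (2005), arXiv:math-ph/0502004.

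\bibitem{BDM} H.~Bostelmann, C.~D'Antoni, and G.~Morsella, Commun. Math. Phys. \textbf{285}, 763 (2009), arXiv:0711.4237.

\bibitem{Eps} H.~Epstein, Nuovo Cimento \textbf{27}, 886 (1963).

\bibitem{FR} J.~Feldman and R.~Raczka, Ann. Phys. (N.Y.) \textbf{108}, 212 (1977).

\bibitem{GP} M.~Gubinelli and P.~Paulovics, \emph{Composite local observables of sine-Gordon via stochastic analysis}, arXiv:2611.14296.

\bibitem{FHJ} S.~Fubini, A.~J. Hanson, and R.~Jackiw, Phys. Rev. D \textbf{7}, 1732 (1973).

\bibitem{Eld} R.~Eldan, Geom. Funct. Anal. \textbf{23}, 532 (2013).

\bibitem{DSS} J.~Ding, J.~Song, and R.~Sun, Probab. Theory Relat. Fields \textbf{186}, 477 (2023), arXiv:2107.09243.

\bibitem{BD} R.~Bauerschmidt and B.~Dagallier, \emph{Log-Sobolev inequality for the $\vp^4_2$ and $\vp^4_3$ measures}, Commun. Pure Appl. Math. \textbf{77}, 2579 (2024), arXiv:2202.02295.

\bibitem{AW} M.~Aizenman and S.~Warzel, \emph{Entanglement entropy bounds for pure states of rapid decorrelation}, arXiv:2406.10194.

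\bibitem{BG} N.~Barashkov and T.~S. Gunaratnam, \emph{The Markov property for $\vp^4_3$ on the cylinder}, arXiv:2506.21466.

\bibitem{PW} J.~Peroni and H.~Weber, \emph{Ergodicity of the infinite-volume $\Phi^4_3$ dynamics up to the critical temperature}, arXiv:2612.37339, Theorem~1.1 and Sec.~1.5.

\bibitem{FO} J.~Feldman and K.~Osterwalder, Ann. Phys. (N.Y.) \textbf{97}, 80 (1976); J.~Magnen and R.~S\'en\'eor, Ann. Inst. Henri Poincar\'e A \textbf{24}, 95 (1976).

\bibitem{DHYZ} P.~Duch, M.~Hairer, J.~Yi, and W.~Zhao, \emph{Ergodicity of infinite volume $\Phi^4_3$ at high temperature}, arXiv:2508.07776.

\bibitem{GJ} J.~Glimm and A.~Jaffe, \emph{Quantum Physics}, 2nd ed. (Springer, New York, 1987), Chaps.~6, 10, and~19.

\bibitem{DF} W.~Driessler and J.~Fr\"ohlich, Ann. Inst. Henri Poincar\'e A \textbf{27}, 221 (1977).

\bibitem{BFS1} D.~Brydges, J.~Fr\"ohlich, and A.~Sokal, Commun. Math. Phys. \textbf{91}, 117 (1983).

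\bibitem{BFS2} D.~Brydges, J.~Fr\"ohlich, and A.~Sokal, Commun. Math. Phys. \textbf{91}, 141 (1983).

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer, Commun. Math. Phys. \textbf{50}, 79 (1976).

\bibitem{New} C.~M. Newman, Commun. Math. Phys. \textbf{41}, 1 (1975).

\bibitem{SL} B.~Simon, Commun. Math. Phys. \textbf{77}, 111 (1980); E.~H. Lieb, \emph{ibid.} \textbf{77}, 127 (1980).

\bibitem{LS} R.~S. Liptser and A.~N. Shiryaev, \emph{Statistics of Random Processes I}, 2nd ed. (Springer, Berlin, 2001).

\bibitem{Nel} E.~Nelson, J. Funct. Anal. \textbf{12}, 97 (1973).

\bibitem{Mat} J.~N. Mather, Indag. Math. \textbf{30}, 479 (1968).

\end{thebibliography}

\end{document}
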